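\documentclass{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\DM}{\mathrm{DM}^{\mathrm{eff}}}
\newcommand{\Sm}{\mathrm{Sm}_k}
\newcommand{\Sch}{\mathrm{Sch}_k}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ztr}{\Z_{\mathrm{tr}}}
\newcommand{\ze}{z_{\mathrm{equi}}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\lra}{\longrightarrow}
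\newcommand{\bu}{\bullet}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title{Frobenius, convergence of motivic spectral sequences,\\ and algebraic cycles at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a perfect field of characteristic $p$.
We show that the mod $p$ slice spectral sequence of an arbitrary motivic spectrum, evaluated in a fixed weight on a smooth $d$-fold, involves at most $d+1$ slices.
This gives the $p$-primary case of Voevodsky's convergence conjecture, and a horizontal vanishing line in each weight of the mod $p$ motivic Adams spectral sequence.
The same use of Frobenius removes resolution of singularities, with no prime inverted, from Friedlander--Voevodsky duality and from the localization triangle for motives with compact support of quasi-projective schemes.
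As an application we compute the mod $p^m$ Suslin homology of smooth varieties over an algebraically closed field and show that it is finite.
\end{abstract}
\tableofcontents

\section{Introduction}
Most computations in motivic stable homotopy theory are made with the Adams spectral sequence or the slice spectral sequence.
To use either one we need three things: its input, its differentials, and the knowledge that it converges.
Tilson \cite{Tilson} produced differentials over $\mathbb{R}$ from squaring operations.
The differentials on the Hopf classes that he predicted were later established over all fields of characteristic different from $2$ by Balderrama, Culver and Quigley \cite{BCQ}.

The hardest case has been that in which the prime is the characteristic of the base field.
Steenrod operations were constructed there by Annala and Elmanto \cite{AE}.
Very recently Bachmann and Hopkins \cite{BH} determined the Steenrod algebra, proved the Hopkins--Morel isomorphism, and computed the $p$-complete stable stems.
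Once we leave cellular objects, however, both the convergence theorems and the theorems identifying the input with algebraic cycles have relied on resolution of singularities or on inverting $p$.
In this paper we prove theorems of both kinds that need neither.
We do not use \cite{BH}.

Throughout, $k$ is a perfect field of characteristic $p>0$.
For $E\in\SH(k)$ and a smooth $k$-scheme $U$ we write
\[
\pi_{a,w}E(U)=[\Sigma^{a,w}\Sigma^\infty U_+,E].
\]

\begin{thm}\label{thm:slices}
Let $E\in \SH(k)$ be $n$-effective and let $U$ be smooth of dimension $d$.
If $n>w+d$, then $\pi_{a,w}E(U)$ is uniquely $p$-divisible for every $a$.

Consequently, for every $E\in\SH(k)$, the slice spectral sequence for $\pi_{*,w}(E/p^m)(U)$ involves only the slices $s_w,\ldots,s_{w+d}$ and converges strongly.
\end{thm}

There is no compactness, cellularity or connectivity hypothesis on $E$.
The bound is sharp, since the symbol $\{t_1,\ldots,t_d\}\in H^{d,d}(\Gm^d;\Z)$ is not divisible by $p$.

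Voevodsky conjectured that the slice tower of a compact spectrum converges \cite[Conjecture 13]{VOpen}.
Levine \cite{LevConv} observed that a hypothesis on the field is needed, and proved the conjecture for fields of finite cohomological dimension after inverting the characteristic; see also \cite{BEO}.
Part (1) below is his theorem with nothing inverted.
Part (2) should be compared with the convergence theorems of Hu, Kriz and Ormsby \cite{HKO} and Mantovani \cite{Man}.

\begin{cor}\label{cor:conv}
\begin{enumerate}
\item Suppose that $k$ has finite cohomological dimension, that $E\in\SH(k)$ is compact, and that $L/k$ is a finitely generated field.
For each $(a,w)$ we have $\pi_{a,w}(f_qE)(L)=0$ for $q\gg0$.
\item Let $k$ be any perfect field of characteristic $p$, let $E$ be $n$-effective for some $n\in\Z$, and let $U$ be smooth of dimension $d$.
Put $N=\max(0,w+d-n+1)$.
The $\HH\F_p$-based Adams spectral sequence for $\pi_{*,w}(E/p^m)(U)$ converges strongly and has $E_{mN+1}^s=0$ for $s\geq mN$.
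The $\HH\F_p$-nilpotent completion of $E$ is its $p$-completion.
\end{enumerate}
\end{cor}

Our second theorem concerns the input.
Write $\ze(X,r)$ for the presheaf of equidimensional cycles of relative dimension $r$, and $z_r(X,\bu)$ for Bloch's cycle complex.
The motive with compact support $M^c(X)$ is the image of $\ze(X,0)$ in Voevodsky's category $\DM(k)$, with integer coefficients.

\begin{thm}\label{thm:cycles}
Let $X$ be a quasi-projective $k$-scheme, let $U$ be smooth and quasi-projective of pure dimension $n$, and let $r\geq0$.
Both inclusions
\[
\ze(X,r)(U\times\Delta^\bu)\lra \ze(X\times U,r+n)(\Delta^\bu)\lra z_{r+n}(X\times U,\bu)
\]
are quasi-isomorphisms.
For $Z\subset X$ closed there is a distinguished triangle
\[
M^c(Z)\lra M^c(X)\lra M^c(X-Z)\lra M^c(Z)[1]
\]
in $\DM(k)$, and $\Hom(\Z(r)[2r+i],M^c(X))\cong \CH_r(X,i)$.
\end{thm}

The first quasi-isomorphism is Friedlander--Voevodsky duality.
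Assuming resolution of singularities, these statements are due to Friedlander, Suslin and Voevodsky; see \cite{FV} and \cite[Lectures 16 and 19]{MVW}.
Kelly \cite{Kelly} proved them after inverting $p$.
Suslin \cite{Suslin} proved the second quasi-isomorphism unconditionally for affine schemes, and we use his result.

Finally we consider Suslin homology $H^S_*$.
Over an algebraically closed field and with finite coefficients prime to $p$, Suslin and Voevodsky \cite{SV} identified it with the dual of \'etale cohomology.
Geisser \cite{GeiSus} studied the $p$-part, and obtained finiteness and birational invariance assuming resolution of singularities.

\begin{thm}\label{thm:suslin}
\begin{enumerate}
\item The integral Suslin homology of separated $k$-schemes of finite type has long exact sequences for abstract blow-up squares.
\item Let $k$ be algebraically closed, and let $X$ be smooth and connected with function field $K$.
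Then $H^S_i(X;\Z/p^m)$ is finite, vanishes for $i>\dim X$, and is Pontryagin dual to
\[
\colim_Y H^i_{\et}(Y;\Z/p^m),
\]
where $Y$ runs over the projective models of $K$.
\end{enumerate}
\end{thm}

The idea behind all three theorems is that the algebraic simplices have a Frobenius of their own, and that it is homotopic to the identity.
We may therefore make the simplices perfect while leaving the variety alone.
Perfecting the variety as well would destroy the $p$-primary information in positive weight; compare \cite{EK}.
The use of Frobenius to prove unique $p$-divisibility goes back to Hiller and Kratzer in $K$-theory, see \cite{Hiller}, and for $E$ a twist of $\HH\Z$ Theorem \ref{thm:slices} follows from the work of Geisser and Levine \cite{GL}.
Testing statements on perfect valuation rings by means of Temkin's theorem is also a known technique; see \cite{AD} and \cite{KM}.

\begin{rmk}
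We do not recover every consequence of resolution of singularities.
In particular we do not show that $M^c(X)$ is compact, that it satisfies a K\"unneth formula, or that motives of smooth varieties are dualizable.
\end{rmk}

\subsection{Outline of the paper}
Section \ref{sec:background} states the results from the literature on which we depend, and Section \ref{sec:outline} explains how the argument is put together.
Section \ref{sec:frob} contains three elementary facts about Frobenius.
Sections \ref{sec:supports}, \ref{sec:val} and \ref{sec:moving} are independent of one another.
They treat cohomology with supports, a valuative criterion for acyclicity, and a moving lemma.
The theorems are assembled in Section \ref{sec:main}, which ends with applications.

\section{Background}\label{sec:background}
We write $\Sch$ for the separated $k$-schemes of finite type and $\Sm$ for the smooth ones.
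Presheaves are extended to filtered colimits of algebras by continuity.
As usual $\Delta^m=\Spec k[t_0,\ldots,t_m]/(\sum t_i-1)$ and $T=\A^1/(\A^1-0)$.
For any presheaf $F$ of abelian groups or spectra, the restrictions $F(\A^1\times\Delta^\bu)\to F(\Delta^\bu)$ at $0$ and $1$ are homotopic, by the prism decomposition \cite[Lemma 2.18]{MVW}.

\subsection{Slices and the homotopy coniveau tower}
Let $\SH^{S^1}(k)$ be the category of $\A^1$-invariant Nisnevich sheaves of spectra on $\Sm$, and let $\omega^\infty:\SH(k)\to\SH^{S^1}(k)$ be the forgetful functor.
In either category an object is \emph{$n$-effective} if it lies in the localizing subcategory generated by the $T^n\wedge Y_+$ with $Y$ smooth.
The $n$-effective cover is $f_nE$, and $s_nE=f_nE/f_{n+1}E$.
We have $s_0\one=\HH\Z$ \cite{LevCon}, and slices are $\HH\Z$-modules \cite{Pelaez}.

For $E\in\SH^{S^1}(k)$ and $W\subset Y$ closed, let $E_W(Y)$ be the fiber of $E(Y)\to E(Y-W)$.
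Put
\[
E^{(n)}(U,m)=\colim_W E_W(U\times\Delta^m),
\]
where $W$ runs over the closed subsets that meet $U\times F$ in codimension at least $n$ for every face $F\subseteq\Delta^m$.

\begin{thm}[Levine]\label{thm:levine}
\begin{enumerate}
\item The functor $\omega^\infty$ preserves $n$-effective objects for $n\geq0$.
\item If $k$ is infinite, the map $|E^{(n)}(U,\bu)|\to |E(U\times\Delta^\bu)|\simeq E(U)$ that forgets supports is equivalent to $(f_nE)(U)\to E(U)$.
\end{enumerate}
\end{thm}

Part (1) is \cite[Theorem 9.0.3]{LevCon}; see also \cite[Theorem 5.1]{BE}.
Part (2) is \cite[Theorems 4.1.1 and 7.1.1]{LevCon}.

\subsection{Cycles}
For $X\in\Sch$ and $S$ smooth and connected, $\ze(X,r)(S)$ is the free abelian group on the closed integral subschemes of $X\times S$ that dominate $S$ and whose nonempty fibers have dimension $r$.
Equivalently, these subschemes have dimension $r+\dim S$ and fibers of dimension at most $r$.
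The subschemes that are finite and surjective over $S$ span $\Ztr(X)(S)$.
These are presheaves with transfers \cite[Lectures 2 and 16]{MVW}.

We will use that such a cycle is determined by its generic fiber, and that the support of a pullback lies in the preimage of the support.
Pullback along a dominant map is base change on generic fibers.
Pullback to a smooth divisor is intersection with that divisor.

The Suslin complex is $C_*(X)=\Ztr(X)(\Delta^\bu)$, with homology $H^S_*(X)$.
For smooth $X$ it computes the maps from $\Z$ to $M(X)$ in $\DM(k)$ \cite[Lecture 14]{MVW}.
We need three more facts.
\begin{itemize}
\item[(S)] For $X$ affine and equidimensional and $r\geq0$, the map $\ze(X,r)(\Delta^\bu)\to z_r(X,\bu)$ is a quasi-isomorphism \cite{Suslin}, \cite[Theorem 18.3]{MVW}.
\item[(B)] For $X$ quasi-projective and $Z$ closed, $z_r(Z,\bu)\to z_r(X,\bu)\to z_r(X-Z,\bu)$ is a fiber sequence \cite{Bloch}.
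\item[(G)] For $k$ algebraically closed and $Y$ proper, the groups $\CH_0(Y,i;\Z/p^m)$ and $H^i_{\et}(Y;\Z/p^m)$ are finite and naturally Pontryagin dual \cite{GeiDual}.
\end{itemize}

\subsection{The cdh topology and valuation rings}
\begin{thm}[Cisinski {\cite[Proposition 3.7]{Cis}}]\label{thm:cisinski}
For $E\in\SH(k)$, the presheaf $X\mapsto\map_{\SH(X)}(\one_X,E_X)$ is a cdh sheaf on $\Sch$ that extends $\omega^\infty E$.
\end{thm}

The cdh topology on $\Sch$ is hypercomplete \cite{VCdh}, and the henselian valuation rings form a conservative family of points \cite{GK}.
So a presheaf of spectra that vanishes on all henselian valuation rings has zero cdh sheafification.

\begin{thm}[Temkin]\label{thm:temkin}
A perfect valuation ring over $k$ is the filtered union of its smooth $k$-subalgebras.
\end{thm}

This is a consequence of inseparable local uniformization \cite{Temkin}; see \cite[Proposition 4.1.1]{AD}.

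\section{An outline of the method}\label{sec:outline}
There are four ingredients.
\begin{enumerate}
\item Replacing $\Delta^\bu$ by its perfection does not change the realization of $F(\Delta^\bu)$.
This is Lemma \ref{lem:simplex}.
\item Frobenius on $T$ is divisible by $p$.
Hence, after perfecting $S$, mod $p$ cohomology of $U\times S$ does not see closed subsets that fail to dominate $S$.
This is Proposition \ref{prop:supports}.
\item To show that $F(\Delta^\bu)$ is acyclic it is enough to check that $F$ vanishes on perfect valuation rings.
This is Proposition \ref{prop:val}.
It replaces the step in \cite{FV} where a flattening blow-up of the parameter space is resolved.
\item Families of cycles can be made equidimensional over a smooth variety $U$ by working on an arbitrary, possibly singular, projective closure of $U$.
This is Proposition \ref{prop:moving}.
\end{enumerate}
The first two give Theorem \ref{thm:slices}, because a subset of $U\times\Delta^m$ of codimension greater than $\dim U$ cannot dominate $\Delta^m$.
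The third only gives information about sections over the perfect field $k$.
The fourth converts sections over $U$ into sections over $k$, and this is how we obtain statements in $\DM(k)$.

\section{Frobenius}\label{sec:frob}
For $X\in\Sch$, let $X^{1/p}$ be the scheme $X$ with its structure map followed by the Frobenius of $\Spec k$.
As $k$ is perfect, $X\mapsto X^{1/p}$ is an autoequivalence of $\Sch$.
It preserves smooth schemes and Nisnevich and cdh squares.
The absolute Frobenius is a natural $k$-morphism
\[
\Fr_X:X^{1/p}\lra X.
\]
It is a universal homeomorphism, and $(\Fr_X)^{1/p}=\Fr_{X^{1/p}}$.
If $X$ is defined over $\F_p$, we identify $X^{1/p}$ with $X$, and then $\Fr_X$ raises coordinates to the $p$th power.
In particular we get a cosimplicial map
\[
\phi:\Delta^\bu\lra\Delta^\bu,\qquad (t_0,\ldots,t_m)\mapsto(t_0^p,\ldots,t_m^p).
\]

\begin{lemma}\label{lem:simplex}
For any presheaf $F$, the endomorphism $\phi^*$ of $|F(\Delta^\bu)|$ is homotopic to the identity.
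\end{lemma}
\begin{proof}
The structure maps of $\Delta^\bu$ are linear, so $(s,t)\mapsto(1-s)t+s\phi(t)$ is a cosimplicial map $\A^1\times\Delta^\bu\to\Delta^\bu$.
Now restrict to $s=0$ and $s=1$.
\end{proof}

\begin{lemma}\label{lem:T}
In $\SH^{S^1}(k)$, the endomorphism of $T$ induced by $x\mapsto x^p$ is divisible by $p$.
\end{lemma}
\begin{proof}
The collapse map $(\PP^1,\infty)\to\PP^1/(\PP^1-0)=T$ is an equivalence and commutes with Frobenius.
The polynomials $x^p-sx$ give a pointed $\A^1$-homotopy from the Frobenius of $\PP^1$ to $\wp(x)=x^p-x$.
The composite of $\wp$ with the collapse map factors as
\[
\PP^1\lra \PP^1/(\PP^1-\F_p)\simeq\bigvee_{a\in\F_p}\PP^1/(\PP^1-a)\stackrel{\wp}{\lra}T,
\]
so it is a sum of $p$ maps.
These differ from one another by translations of $\PP^1$, since $\wp(x+a)=\wp(x)$.
Translations are $\A^1$-homotopic to the identity through pointed maps, so the $p$ summands are equal.
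\end{proof}

\begin{lemma}\label{lem:suslinfrob}
\begin{enumerate}
\item For every $X\in\Sch$, the map $\Fr_{X*}:C_*(X^{1/p})\to C_*(X)$ is a quasi-isomorphism.
\item For $X$ smooth and $X'\subset X$ open and dense, $C_*(X')/p^m\to C_*(X)/p^m$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
Applying $(-)^{1/p}$ to cycles gives an isomorphism of complexes $b:C_*(X)\to C_*(X^{1/p})$.
Let $W\subset X\times\Delta^m$ be an integral finite correspondence.
Both $\Fr_{X*}b(W)$ and $\phi^*W$ are supported on the irreducible set $(1\times\phi)^{-1}W$, and both have the same degree over $\Delta^m$ as $W$.
So they are equal.
Thus $\Fr_{X*}b=\phi^*$, and (1) follows from Lemma \ref{lem:simplex}.

For $Y$ smooth put $G_i(Y)=\Hom(\Z[i],M(Y)(1)[2])$.
This is a summand of $H_i^S(Y\times\PP^1)$, compatibly with Frobenius.
The map $G_i(Y^{1/p})\to G_i(Y)$ induced by $\Fr_{Y\times\PP^1}$ is bijective by (1), and is divisible by $p$ by Lemma \ref{lem:T}.
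So $p$ is injective on its source and surjective on its target.
As $Y$ is arbitrary, every $G_i(Y)$ is uniquely $p$-divisible.
Stratify $X-X'$ by smooth schemes and use the Gysin triangle \cite[Theorem 15.15]{MVW}.
This shows that the cone of $M(X')\to M(X)$ lies in the thick subcategory generated by the $M(Y)(1)$, which proves (2).
\end{proof}

\section{Cohomology with supports}\label{sec:supports}
Fix $E\in\SH^{S^1}(k)$ and a smooth scheme $U$.

\begin{defn}
For $S$ smooth and $W\subset U\times S$ closed, put
\[
E^\flat_W(U,S)=\colim_j E_{W_j}(U\times S^{1/p^j}).
\]
Here the transition maps are pullback along $1_U\times\Fr$, and $W_j$ is the preimage of $W$.
\end{defn}

\begin{prop}\label{prop:supports}
If $W\subset U\times Z$ for a nowhere dense closed subset $Z\subset S$, then $p$ acts invertibly on $E^\flat_W(U,S)$.
\end{prop}
\begin{proof}
We induct on $\dim Z$, the case $Z=\emptyset$ being trivial.
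For $Z'\subset Z$ closed there is a fiber sequence
\[
E^\flat_{W\cap(U\times Z')}(U,S)\lra E^\flat_W(U,S)\lra E^\flat_{W-(U\times Z')}(U,S-Z').
\]
By induction we may therefore remove from $S$ any closed subset that is nowhere dense in $Z$.
Using excision as well, we may assume that $Z$ is smooth and connected of codimension $c\geq1$, and that there are Nisnevich neighborhoods
\[
(S,Z)\longleftarrow(S',Z)\lra(Z\times\A^c,Z\times0)
\]
as in \cite[Section 3, Lemma 2.28]{MV}.
These remain Nisnevich neighborhoods after applying $(-)^{1/p^j}$ and multiplying by $U$, and they commute with Frobenius.
So we may assume that $S=Z\times\A^c$.

Put $Y_j=U\times Z^{1/p^j}$.
Then
\[
E_{W_j}(U\times S^{1/p^j})=\map\big(Y_j/(Y_j-W_j)\wedge T^c,\,E\big).
\]
The transition maps are induced by $1_U\times\Fr$ on the first smash factor and by Frobenius on each copy of $T$.
By Lemma \ref{lem:T} every transition map is divisible by $p$.
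Since $p^2$ is zero on $E/p$, the colimit vanishes mod $p$.
\end{proof}

\section{A valuative criterion for acyclicity}\label{sec:val}
\begin{defn}
A presheaf $F$ on $\Sm$ is \emph{negligible} if $F(V)=0$ for every perfect henselian valuation ring $V$ over $k$.
Here $F(V)$ is the colimit over the smooth subalgebras of $V$; see Theorem \ref{thm:temkin}.
\end{defn}

\begin{prop}\label{prop:val}
If $F$ is a negligible presheaf with transfers, then the complex $F(\Delta^\bu)$ is acyclic.
\end{prop}
\begin{proof}
We first construct a cohomology theory that detects $F(\Delta^\bu)$.
For $S\in\Sm$ put
\[
I(S)=\Hom(C_*(S),\Q/\Z).
\]
Let $\mathbb{L}$ be the left adjoint of the forgetful functor from the derived category of presheaves with transfers to presheaves of spectra on $\Sm$.
It sends the presheaf represented by $S$ to $\Ztr(S)$.
For every presheaf of spectra $G$ we have
\[
\map(G,I)\simeq\Hom\big((\mathbb{L}G)(\Delta^\bu),\Q/\Z\big),
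\]
since both sides take colimits to limits and they agree naturally on representables.
As $F$ has transfers, the unit and counit exhibit it as a retract of $\mathbb{L}F$ in presheaves of spectra.
So $F(\Delta^\bu)$ is a retract of $(\mathbb{L}F)(\Delta^\bu)$, and it is enough to show that $\map(F,I)=0$.

Next we extend $I$ to singular schemes.
It is a complex of presheaves with transfers.
It is $\A^1$-invariant and satisfies Nisnevich descent, because $C_*(S)$ computes maps from $\Z$ to $M(S)$.
So it is an object of $\DM(k)$.
By the cancellation theorem \cite{VCancel}, $I\simeq\omega^\infty\mathbf{I}$ for some $\mathbf{I}\in\SH(k)$.
Theorem \ref{thm:cisinski} extends $I$ to a cdh sheaf $I'$ on $\Sch$.
Put
\[
J(X)=\colim_jI'(X^{1/p^j}).
\]
This is again a cdh sheaf, since filtered colimits preserve cartesian squares.
It takes every $\Fr_X$ to an equivalence.
By Lemma \ref{lem:suslinfrob}(1), its restriction to $\Sm$ is still $I$.

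Let $F'$ be the left Kan extension of $F$ to $\Sch$ as a presheaf of spectra.
Then $F'$ restricts to $F$, and $\map(F,I)\simeq\map(F',J)$.
For a presheaf $G$ on $\Sch$ write $G^{(1)}(X)=G(X^{1/p})$.
The functor $G\mapsto G^{(1)}$ preserves colimits.
When $G$ is represented by $Y^{1/p}$, the natural map $G\to G^{(1)}$ is represented by $\Fr_Y$.
Hence $\map(G^{(1)},J)\to\map(G,J)$ is an equivalence for every $G$.
It follows that
\[
\map(F',J)\simeq\map(F'',J),\qquad\text{where } F''(X)=\colim_jF'(X^{1/p^j}).
\]

If $V$ is a henselian valuation ring, then $V_{\perf}$ is a perfect henselian valuation ring, and $F''(V)=F'(V_{\perf})$.
Since $V_{\perf}$ is a filtered colimit of smooth algebras, this is $F(V_{\perf})$, which is zero.
So the cdh sheafification of $F''$ vanishes, and $\map(F'',J)=0$.
\end{proof}

The next lemma is the flattening argument of Friedlander and Voevodsky \cite{FV}, carried out along one valuation.

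\begin{lemma}\label{lem:negligible}
Let $X\in\Sch$ and let $Z\subset X$ be closed.
In each of the following left exact sequences, the cokernel of the last map is negligible.
\begin{enumerate}
\item $0\to\ze(Z,r)\to\ze(X,r)\to\ze(X-Z,r)$.
\item $0\to\Ztr(Z')\to\Ztr(Z)\oplus\Ztr(X')\to\Ztr(X)$, where $X'\to X$ is proper and an isomorphism over $X-Z$, and $Z'$ is the preimage of $Z$.
\item $0\to\Ztr(X_1\cap X_2)\to\Ztr(X_1)\oplus\Ztr(X_2)\to\Ztr(X)$, for an open cover $X=X_1\cup X_2$.
\end{enumerate}
Hence each sequence becomes a fiber sequence on $\Delta^\bu$.
\end{lemma}
\begin{proof}
Left exactness is seen by sorting integral cycles according to whether they lie over $Z$, or over $X_1$ and $X_2$.
Let $V$ be a perfect henselian valuation ring.
Let $S=\Spec R$ for a smooth subalgebra $R\subset V$, and let $W$ be an integral cycle over $S$ in the last term.
We must lift $W$ after enlarging $R$.

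(1) Let $\overline W$ be the closure of $W$ in $X\times S$.
By \cite[Th\'eor\`eme 5.2.2]{RG} there is a blow-up $S_1\to S$, birational to $S$, over which the strict transform $W_1$ of $\overline W$ is flat.
The map $\Spec V\to S$ is dominant, so it lifts to $S_1$ by the valuative criterion.
By Theorem \ref{thm:temkin} the lift factors through $S'=\Spec R'$ for a smooth $R'$ with $R\subset R'\subset V$.
The subscheme $W_1\times_{S_1}S'\subset X\times S'$ is flat over $S'$ and its generic fiber has pure dimension $r$.
So its cycle belongs to $\ze(X,r)(S')$.
The restriction of this cycle to $X-Z$ has the same generic fiber as the pullback of $W$, and is therefore equal to it.

(2) If $W\subset Z\times S$ there is nothing to do.
Otherwise there is a unique integral closed subscheme of $X'\times S$ mapping birationally to $W$.
It is proper over $S$.
Flatten it as in (1).
The result is proper and flat over $S'$ with finite generic fiber, so it is finite.
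Its cycle pushes forward to the pullback of $W$, as we see on generic fibers.

(3) The scheme $W\times_S\Spec V$ is finite over a henselian local ring, so it is a finite disjoint union of local schemes.
Each of these maps into $X_1$ or into $X_2$.
Such a decomposition already exists over some $R'$, and it splits the pullback of $W$ as required.

The last assertion follows from Proposition \ref{prop:val}.
\end{proof}

\section{A moving lemma}\label{sec:moving}
Let $X$ be quasi-projective, let $P$ be projective of pure dimension $n$, and let $U\subset P$ be a smooth open subscheme.
Fix $r\geq0$ and put $\mathcal Z=\ze(X\times P,r+n)$.
For $\zeta\in\mathcal Z(S)$ we write $|\zeta|_s\subset X\times P$ and $|\zeta|_{y,s}\subset X\times\{y\}$ for the fibers of its support over geometric points $s$ of $S$ and $(y,s)$ of $P\times S$.

\begin{defn}
For $e\geq0$, let $\mathcal Z_e(S)$ consist of the cycles $\zeta\in\mathcal Z(S)$ such that $\dim|\zeta|_{y,s}\leq r+e$ for all $y\in U$ and $s\in S$.
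\end{defn}

These are subpresheaves with transfers, and $\mathcal Z_0\subset\cdots\subset\mathcal Z_n=\mathcal Z$.
The following result is modeled on the moving lemma of Friedlander and Lawson \cite{FL}.
Their idea is that hypersurfaces of very high degree move all members of a bounded family at once.
We give a proof because we need both $X$ and $P$ to be allowed singular.

\begin{prop}\label{prop:moving}
The inclusion $\mathcal Z_0(\Delta^\bu)\to\mathcal Z(\Delta^\bu)$ is a quasi-isomorphism.
\end{prop}
\begin{proof}
We show that $(\mathcal Z_e/\mathcal Z_{e-1})(\Delta^\bu)$ is acyclic for $e\geq1$.
Base change along a finite field extension, followed by pushforward, is multiplication by the degree.
If $k$ is finite, we apply this in its pro-$\ell$ extensions for two different primes $\ell$.
So we may assume that $k$ is infinite.
Represent a homology class by $\zeta\in\mathcal Z_e(\Delta^m)$ with all of its faces in $\mathcal Z_{e-1}$.

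\smallskip
\emph{Step 1: a family of complete intersections.}
Let $\overline X$ be a projective closure of $X$, and let $\mathcal L$ be very ample on $\overline X\times P\times P$.
Let $\delta(x,y)=(x,y,y)$, and let $\mathcal I$ be the ideal of the image of $\delta$.
Choose $N_0$ such that $\mathcal I\otimes\mathcal L^{N_0}$ is globally generated.
Take $M$ large, put $N=N_0+M$, and consider
\[
f=(f_1,\ldots,f_n)\in H^0(\mathcal I\otimes\mathcal L^N)^n,\qquad g=(g_1,\ldots,g_n)\in H^0(\mathcal L^N)^n.
\]
For $t\in\A^1$, let $D_t\subset X\times P\times P$ be the common zero locus of the sections $h_i=(1-t)f_i+tg_i$.
Put $D_t^\circ=D_t$ for $t\neq0$, and $D_0^\circ=D_0-\delta(X\times P)$.
At a point of $\delta(X\times U)$ the fiber of $\mathcal I$ has dimension $n$, because $U$ is smooth.
Let $R\subset X\times U$ be the closed subset over which the $f_i$ fail to be a basis of this fiber.

We claim that for general $(f,g)$ the following hold at all geometric points $x\in X$, $y\in P$, $s\in\Delta^m$ and $t\in\A^1$.
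\begin{itemize}
\item[(a)] The set $D_t^\circ\cap(\{x\}\times\{y\}\times P)$ is finite.
\item[(b)] The set $D_t^\circ\cap(|\zeta|_s\times\{y\})$ has dimension at most $r$.
\item[(c)] If $y\in U$, then $R\cap|\zeta|_{y,s}$ has dimension at most $r+e-1$.
\end{itemize}
Failure of these conditions is constructible in $(f,g,x,y,s,t)$.
The parameters $(x,y,s,t)$ range over a scheme whose dimension is independent of $M$.
So it suffices to show that, for fixed parameters, the bad pairs $(f,g)$ have codimension at least $M$.

Given $M$ distinct geometric points, the sections of $\mathcal L^N$ surject onto the sum of its fibers at these points.
The same is true of $\mathcal I\otimes\mathcal L^N$, since $\mathcal L^M$ separates the points.
For fixed $t\neq0$, the map $(f_i,g_i)\mapsto h_i$ is a linear surjection onto $H^0(\mathcal L^N)$, and for $t=0$ we have $h_i=f_i$.
So it is at least $M$ linear conditions for $h_i$ to vanish on a given irreducible set of positive dimension, provided that for $t=0$ the set is disjoint from the image of $\delta$.
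Now cut by $h_1,\ldots,h_n$ in turn.
Outside codimension $M$, each cut lowers the dimension of every component of positive dimension.
As $P$ has dimension $n$ and $|\zeta|_s$ has dimension at most $r+n$, this proves (a) and (b).
For (c), choose $M$ points on each component of $|\zeta|_{y,s}$ of dimension $r+e\geq1$.
If $R$ contains that component, then $M$ independently varying $n\times n$ matrices are all singular, which is a condition of codimension $M$.
This proves the claim.
Fix such a pair $(f,g)$ defined over $k$.

\smallskip
\emph{Step 2: the homotopy.}
Let $S$ be a face of $\Delta^m$, possibly $\Delta^m$ itself, and let $\xi\in\mathcal Z(S)$ be supported in $|\zeta|$.
Intersect the cycle $\xi\times P\times\A^1$ on $X\times P\times P\times S\times\A^1$ with the $n$ divisors $h_i=0$.
By (a), the intersection of the supports is finite over $|\xi|\times\A^1$.
So it has at most the expected dimension, and the intersection class is a well-defined cycle.
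Push this cycle forward along the projection that forgets the first copy of $P$, and call the result $H(\xi)$.

The cycle $H(\xi)$ has dimension $r+n+\dim S+1$, and its fibers over $S\times\A^1$ have dimension at most $r+n$.
Thus $H(\xi)\in\mathcal Z(S\times\A^1)$.
The construction commutes with restriction to faces and to $t=0,1$.
Indeed these restrictions are intersections with divisors, and such intersections commute with each other and with proper pushforward \cite[Proposition 2.3 and Corollary 2.4.2]{Fulton}.

By (b), the fiber of $|H(\xi)|$ over $(y,s,t)$ has dimension at most $r$ when $t\neq0$.
When $t=0$ it lies in the union of $|\xi|_{y,s}$ and a set of dimension at most $r$.
So $H$ carries $\mathcal Z_j$ to $\mathcal Z_j$ for every $j\geq0$, and $H(\xi)|_{t=1}\in\mathcal Z_0(S)$.

\smallskip
\emph{Step 3: the end $t=0$.}
In a neighborhood of $\delta((X\times U)-R)$ the $f_i$ generate $\mathcal I$.
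There they cut out a section of the smooth projection $X\times P\times U\to X\times P$.
So in this neighborhood the intersection cycle at $t=0$ is $\delta_*\zeta$.
The difference between the intersection cycle and $\delta_*\zeta$ is therefore supported in the union of $D_0^\circ$, $\delta(R)$ and $\delta(X\times(P-U))$.
Its pushforward is $H(\zeta)|_{t=0}-\zeta$.
For $y\in U$, conditions (b) and (c) bound the dimension of its fiber over $(y,s)$ by $\max(r,r+e-1)$.
Hence
\[
H(\zeta)|_{t=0}-\zeta\in\mathcal Z_{e-1}(\Delta^m).
\]

We have shown that $H(\zeta)$ is a cycle of the complex $(\mathcal Z_e/\mathcal Z_{e-1})(\A^1\times\Delta^\bu)$ that restricts to $\zeta$ at $t=0$ and to zero at $t=1$.
So the class of $\zeta$ vanishes.
\end{proof}

\section{The main theorems}\label{sec:main}
\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:slices}]
After twisting we may assume that $w=0$ and $n>d$.
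Suppose first that $k$ is infinite, and put $G=\omega^\infty E$.
By Theorem \ref{thm:levine}, $G$ is $n$-effective and
\[
|G^{(n)}(U,\bu)|\lra|G(U\times\Delta^\bu)|
\]
is an equivalence.
The map $1_U\times\phi$ is a homeomorphism that preserves faces, so it acts compatibly on both sides.
By Lemma \ref{lem:simplex} it acts by an equivalence on the right, and hence on the left.
Therefore
\[
G(U)\simeq\colim_{\phi^*}|G^{(n)}(U,\bu)|\simeq\big|\colim_{\phi^*}G^{(n)}(U,\bu)\big|.
\]
In simplicial degree $m$ the last term is the filtered colimit of the spectra $G^\flat_W(U,\Delta^m)$, over the allowed supports $W$.
Each of these has $\dim W\leq d+m-n<m$, so its image in $\Delta^m$ is not dense.
By Proposition \ref{prop:supports}, $p$ acts invertibly in each simplicial degree, and so on $G(U)$.

Now let $k$ be finite, and let $x\in\pi_{a,0}(E/p)(U)$.
Apply the first case over the pro-$\ell$ extension of $k$ for a prime $\ell\neq p$.
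By continuity, $x$ dies over a finite extension $k'$ of degree prime to $p$.
Restriction to $k'$ followed by transfer is multiplication by an element of $GW(k)$ of rank $[k':k]$ \cite{Hoyois}.
The ideal of rank zero elements of $GW(k)$ is nilpotent, so this element is a unit in $GW(k)/p^2$.
As $p^2x=0$, we get $x=0$.

For the second statement, let $E$ be arbitrary.
We have $\pi_{*,w}(f_qE/p^m)(U)=\pi_{*,w}(E/p^m)(U)$ for $q\leq w$ by the definition of $f_q$.
We have just shown that these groups vanish for $q>w+d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
We begin with the second map.
We must show that $\ze(Y,r)(\Delta^\bu)\to z_r(Y,\bu)$ is a quasi-isomorphism for all quasi-projective $Y$ and all $r\geq0$.
Both sides have localization sequences, by Lemma \ref{lem:negligible}(1) and (B), and the map respects them.
Neither side sees nilpotents.
A nonempty reduced $Y$ has a nonempty integral affine open subscheme, to which (S) applies.
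The claim follows by noetherian induction.

For the first map, choose a projective closure $P$ of $U$ and use the notation of Section \ref{sec:moving}.
Put $\mathcal Y=\ze(X\times U,r+n)$.
Let $\mathcal Y_0(S)\subset\mathcal Y(S)$ consist of the cycles whose fibers over $U\times S$ have dimension at most $r$.
Then $\mathcal Y_0(\Delta^\bu)=\ze(X,r)(U\times\Delta^\bu)$, and $\mathcal Z_0$ is the preimage of $\mathcal Y_0$ under the restriction $\mathcal Z\to\mathcal Y$.
So we have an exact sequence of presheaves with transfers
\[
0\lra\mathcal Z/\mathcal Z_0\lra\mathcal Y/\mathcal Y_0\lra Q\lra0,
\]
where $Q$ is a quotient of the cokernel of $\mathcal Z\to\mathcal Y$.
By Lemma \ref{lem:negligible}(1), $Q$ is negligible.
The outer terms are acyclic on $\Delta^\bu$ by Propositions \ref{prop:moving} and \ref{prop:val}.
Hence so is the middle term.

It now follows from (B) that
\[
\ze(Z,0)(U\times\Delta^\bu)\lra\ze(X,0)(U\times\Delta^\bu)\lra\ze(X-Z,0)(U\times\Delta^\bu)
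\]
is a fiber sequence for every smooth quasi-projective $U$.
This gives the triangle in $\DM(k)$.

It also follows from (B) that $U\mapsto\ze(X,0)(U\times\Delta^\bu)$ satisfies Zariski descent on such $U$.
Its Zariski and Nisnevich hypercohomology agree \cite[Proposition 13.10]{MVW}.
So $z_n(X\times U,\bu)$ computes the maps from $M(U)$ to $M^c(X)$, compatibly with open immersions.
Finally, $\Z(r)[2r]$ is the cone of $M(\A^r-0)\to M(\A^r)$, and the fiber of $z_r(X\times\A^r,\bu)\to z_r(X\times(\A^r-0),\bu)$ is $z_r(X,\bu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:suslin}]
Part (1) is Lemma \ref{lem:negligible}(2).
For (2), put
\[
\mathcal S(Y)=\Hom(C_*(Y)/p^m,\Q/\Z)
\]
for $Y\in\Sch$, and extend $\mathcal S$ to all $k$-algebras by continuity.
This complex lies in nonnegative cohomological degrees.
It has Mayer--Vietoris sequences by Lemma \ref{lem:negligible}(3).
By Lemma \ref{lem:suslinfrob} we have $\mathcal S(A)\simeq\mathcal S(A_{\perf})$ for every $k$-algebra $A$, and $\mathcal S(R)\simeq\mathcal S(\Frac R)$ for every smooth domain $R$.
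Likewise $\mathcal S(X)\simeq\mathcal S(K)$.

Let $V$ be a valuation ring of $K/k$.
Writing $V_{\perf}$ as a filtered union of smooth algebras, we find that
\begin{equation}\label{eq:stalk}
\mathcal S(V)\simeq\mathcal S(V_{\perf})\simeq\mathcal S(K_{\perf})\simeq\mathcal S(K).
\end{equation}

Let $\mathfrak R=\lim Y$ be the Riemann--Zariski space of $K/k$, the limit of its projective models.
It is an irreducible spectral space.
A quasi-compact open $\Omega\subset\mathfrak R$ is the preimage of an open $\Omega_Y\subset Y$ for all large $Y$.
The rule $\Omega\mapsto\colim_Y\mathcal S(\Omega_Y)$ has Mayer--Vietoris sequences, so it defines a sheaf of complexes on $\mathfrak R$.
Its stalk at $V$ is $\mathcal S(V)$.
Restriction to the generic point maps it to the constant sheaf with value $\mathcal S(K)$.
This map is an equivalence on stalks by \eqref{eq:stalk}.
Both sheaves lie in nonnegative cohomological degrees, so it is an equivalence.
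Taking global sections and using that $\mathfrak R$ is irreducible, we obtain
\[
\colim_Y\mathcal S(Y)\simeq\mathcal S(K)\simeq\mathcal S(X).
\]

For projective $Y$ we have $\Ztr(Y)=\ze(Y,0)$.
So Theorem \ref{thm:cycles} and (G) give natural isomorphisms $H^i\mathcal S(Y)\cong H^i_{\et}(Y;\Z/p^m)$.
This proves the duality.
The vanishing follows because $H^i_{\et}(Y;\Z/p^m)=0$ for $i>\dim Y$, by the Artin--Schreier sequence.

It remains to prove finiteness.
If $k$ is countable, there are only countably many models $Y$, and each has finite cohomology.
So the Pontryagin dual of $H_i^S(X;\Z/p^m)$ is a countable profinite group, and is therefore finite.
In general, $H_i^S(X;\Z/p^m)$ is the colimit of the corresponding groups over the countable algebraically closed subfields of $k$ containing a fixed field of definition of $X$.
Any countable set of classes comes from one such subfield, so it is finite.
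\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor:conv}]
(1) Levine \cite[Theorem 7.3]{LevConv} shows that $\pi_{a,w}(f_qE)(L)[1/p]=0$ for $q\gg0$ when $E$ lies in the thick subcategory generated by Tate twists of smooth projective varieties.
The same then holds for every compact $E$, because $E[1/p]$ lies in the corresponding thick subcategory of $\SH(k)[1/p]$ by a theorem of Riou \cite[Appendix B]{LYZ}.
Now $L$ is the function field of a smooth variety.
So Theorem \ref{thm:slices} shows that $\pi_{a,w}(f_qE)(L)$ is already a $\Z[1/p]$-module when $q>w+\operatorname{trdeg}(L/k)$.

(2) Let $\overline H$ be the fiber of the unit $\one\to\HH\F_p$.
It is effective, and the Adams tower of $E/p^m$ is $\overline H^{\wedge s}\wedge E/p^m$.
The spectrum $\overline H^{\wedge s}\wedge f_{n+N}E$ is $(n+N)$-effective, and $n+N>w+d$.
By Theorem \ref{thm:slices}, the groups $\pi_{*,w}(-)(U)$ of the tower do not change if we replace $E/p^m$ by
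\[
G=(E/f_{n+N}E)/p^m.
\]
Now $G$ has a filtration with $mN$ quotients of the form $s_qE/p$.
Each is an $\HH\F_p$-module, so $\overline H\to\one$ becomes null after smashing with it.
Hence $\overline H^{\wedge mN}\wedge G\to G$ is null.
Thus any $mN$ consecutive maps in the tower have zero composite on $\pi_{*,w}(-)(U)$.
This gives the vanishing line and strong convergence.

As $U$ and $w$ are arbitrary, it also shows that $\lim_s\overline H^{\wedge s}\wedge E/p=0$.
So the map from $E$ to its $\HH\F_p$-nilpotent completion is an equivalence mod $p$.
The target is $p$-complete, so it is the $p$-completion of $E$.
\end{proof}

For example, take $p=2$, $E=\one$ and $U=\Spec k$.
Then every nonzero class of weight $w$ in $\pi_{*,*}(\one/2)$ has Adams filtration at most $w$, which is the filtration of $h_1^w$.
More generally, no $\eta$-completion is ever needed at the characteristic: if $E$ is $n$-effective for some $n$, then Theorem \ref{thm:slices} gives $\lim_j\Gm^{\wedge j}\wedge E/p=0$, so $E/p$ is $\eta$-complete.

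We end with a sample computation for spectra that need not be cellular.

\begin{cor}
Let $X$ be smooth and projective over an algebraically closed field of characteristic $p$.
Then $\pi_{a,w}(\Sigma^\infty X_+/p^m)=0$ for $w<0$, and $\pi_{a,0}(\Sigma^\infty X_+/p^m)$ is Pontryagin dual to $H^a_{\et}(X;\Z/p^m)$.
\end{cor}
\begin{proof}
The first claim is Theorem \ref{thm:slices} with $U=\Spec k$.
The fiber of $\one\to\HH\Z$ is $1$-effective, so the same theorem identifies the weight zero group with $\pi_{a,0}(\HH\Z/p^m\wedge X_+)$.
By Poincar\'e duality for the smooth projective scheme $X$, this is $\CH_0(X,a;\Z/p^m)$.
Now apply (G).
\end{proof}

\end{document}
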